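\documentclass[runningheads]{llncs}

\usepackage{amsmath,amssymb}
\usepackage{cite}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dig}{dig}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\len}{len}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Tight Bounds for Weighted Additive Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A $+cW$ \emph{spanner} of a graph with maximum edge weight $W$ is a subgraph in which no distance grows by more than $cW$. Ahmed, Bodwin, Sahneh, Kobourov, and Spence constructed $+4W$ spanners on $\Oish(n^{7/5})$ edges and $+8W$ spanners on $O(n^{4/3})$ edges. We show that the first result has the optimal exponent, and we lower the error in the second to its optimal value. Specifically, some weighted graphs need $n^{7/5-o(1)}$ edges in every $+4W$ spanner, while every weighted graph has a $+6W$ spanner on $O(n^{4/3})$ edges. Earlier work reached error $+6W$ only with extra logarithmic factors in the size. The constant $6$ cannot be reduced, even without weights: some unweighted graphs need $n^{4/3+1/207-o(1)}$ edges in every $+5$ spanner. In particular, the well-known question of whether $+4$ spanners on $O(n^{4/3})$ edges always exist has a negative answer. We also obtain $+2W$ subset spanners and $+6W$ pairwise spanners of the same sizes as their unweighted counterparts.
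\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ nodes, positive edge weights, and maximum edge weight $W$. A subgraph $H$ is a \emph{$+cW$ spanner} of $G$ if
\[
\dist_H(s,t)\le \dist_G(s,t)+cW\quad\text{for all } s,t\in V.
\]
A \emph{pairwise} spanner needs this only for a given set $P$ of $p$ demand pairs, and a \emph{subset} spanner is the case $P=S\times S$. One may also ask for \emph{local} error: we fix a shortest path $\pi(s,t)$ for each pair, and replace $W$ by the largest weight $W(s,t)$ on that path.

Unweighted graphs have $+2$ spanners on $O(n^{3/2})$ edges~\cite{ACIM99,EP04}, $+4$ spanners on $\Oish(n^{7/5})$ edges~\cite{Che13}, and $+6$ spanners on $O(n^{4/3})$ edges~\cite{BKMP10}. Woodruff~\cite{Woo06} proved lower bounds of $\Omega(n^{3/2})$ for error $+3$ and $\Omega(n^{4/3})$ for error $+5$, and Abboud and Bodwin~\cite{AB17} showed that no constant error allows an exponent below $4/3$. Ahmed, Bodwin, Sahneh, Kobourov, and Spence~\cite{ABSKS20} carried the constructions over to weighted graphs. They obtained $+4W$ spanners on $\Oish(n^{7/5})$ edges, $+8W$ spanners on $O(n^{4/3})$ edges (pairwise, $O(np^{1/4})$), and $+4W$ subset spanners on $O(n|S|^{1/2})$ edges. Two gaps have remained.
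\begin{enumerate}
\item The last two constructions lose $2W$ against their unweighted versions, and \cite{ABSKS20} asks whether the loss can be removed. Elkin, Gitlitz, and Neiman~\cite{EGN21} achieved local error $+(6+\eps)W(s,t)$ with $O(n^{4/3}/\eps)$ edges; see~\cite{ABHKS21} for pairwise results with local error. La and Le~\cite{LL24} achieved $+6W(s,t)$ with $\Oish(n^{4/3})$ edges. The subset spanners in \cite{EGN21,LL24} likewise pay either an $\eps$ in the error or logarithms in the size.

\item For error $+4W$, the best exponent was known only to lie between $4/3$ and $7/5$. Whether unweighted graphs have $+4$ spanners on $O(n^{4/3})$ edges is regarded as the major open problem on constant additive error (see, e.g.,~\cite{LL24}). Chen, Chen, Tan, and Yang~\cite{CCTY26} recently improved the unweighted pairwise $+4$ bound for some ranges of $p$, but not the all-pairs bound.
\end{enumerate}

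Our main result closes the second gap for weighted graphs.

\begin{theorem}\label{thm:weighted}
For all large $n$, there is an $n$-node weighted graph in which every $+4W$ spanner has at least $n^{7/5}/2^{O(\sqrt{\log n})}$ edges.
\end{theorem}

Thus the exponent $7/5$ of~\cite{ABSKS20} is optimal. The next two theorems close the first gap.

\begin{theorem}\label{thm:six}
Every weighted graph has a $+6W(s,t)$ spanner on $O(n^{4/3})$ edges. For any $p$ demand pairs, it has a $+6W(s,t)$ pairwise spanner on $O(np^{1/4})$ edges.
\end{theorem}

\begin{theorem}\label{thm:subset}
For every weighted graph and every $S\subseteq V$, there is a $+2W(s,t)$ subset spanner on $O(n|S|^{1/2})$ edges.
\end{theorem}

Finally, the constant $6$ in the all-pairs bound of Theorem~\ref{thm:six} is best possible, and weights are not needed to show this.

\begin{theorem}\label{thm:unweighted}
For all large $n$, there is an $n$-node unweighted graph in which every $+5$ spanner, and hence every $+4$ spanner, has at least $n^{4/3+1/207-o(1)}$ edges.
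\end{theorem}

So $+cW$ spanners on $O(n^{4/3})$ edges always exist if and only if $c\ge6$. Table~\ref{tab:results} collects the all-pairs bounds. We do not determine the exponent for $4<c<6$, nor for error $+4$ in unweighted graphs.

\begin{table}[t]
\centering
\setlength{\tabcolsep}{7pt}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|l|l|}
\hline
Error $+cW$ & Upper bound & Lower bound\\ \hline
$2\le c<4$ & $O(n^{3/2})$~\cite{ABSKS20} & $\Omega(n^{3/2})$~\cite{Woo06}\\ \hline
$c=4$ & $\Oish(n^{7/5})$~\cite{ABSKS20} & $n^{7/5-o(1)}$ [\textbf{Theorem~\ref{thm:weighted}}]\\ \hline
$4<c<6$ & $\Oish(n^{7/5})$~\cite{ABSKS20} & $n^{4/3+1/207-o(1)}$ [\textbf{Theorem~\ref{thm:unweighted}}]\\ \hline
$c\ge6$ & $O(n^{4/3})$ [\textbf{Theorem~\ref{thm:six}}] & $\Omega(n^{4/3-\eps})$~\cite{AB17}\\ \hline
\end{tabular}
\smallskip
\caption{Worst-case size of all-pairs spanners of weighted graphs, for constant $c$.}
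\label{tab:results}
\end{table}

\subsection{Technical Overview: What Separates $+4$ From $+6$?}

Both sides of the story start from the same accounting. A sparse spanner may lose $2W$ at each end of a shortest path, where it detours through a cluster center. With a budget of $6W$, it may lose another $2W$ in the middle. With a budget of $4W$, the middle must be exact.

For the upper bounds, the task is to handle the middle. The usual greedy argument charges each new path to the distances that it improves. With real weights, a single distance can improve many times by tiny amounts, and the charging fails. We instead let the nodes \emph{vote} on which edges to add. A theorem of Jiang, Munagala, and Wang~\cite{JMW20} on stable committees supplies a small edge set that no path can improve upon for many nodes at once.

For the lower bounds, we force the two losses at the ends by duplicating terminals. As in~\cite{Woo06}, this leaves three separate places at which a path can be damaged. What is new is that the middle place is a polynomially long path with edges of its own. The duplication works only if each terminal has many first edges, and if choosing the wrong one costs more than $4W$. We get such margins from Behrend sets~\cite{Beh46} and subdivided edges, as in the obstacle product of~\cite{AB17} and its use for subset preservers in~\cite{Bod21}. We get unique shortest paths from convexity, as in~\cite{CE06}.

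Reaching the exponent $7/5$ takes a further idea. We need paths with $\ell$ private edges each, running through layers that are almost complete bipartite graphs. Convex weights make straight lines $y_0+i\cdot(\text{slope})$ the unique shortest paths, but lines drift apart, and the layers then become too wide by a factor of $\ell$. We cancel the drift. Each path also carries a coarse position in $\Z^2$, which it changes at \emph{switches} of many different scales. The switches that a path takes reveal the leading digits of its slope, one digit per scale and coordinate, and they shift $y$ back by the matching amount.

\section{Stable Neighborhoods of Weighted Shortest Paths}

For an integer $d\ge1$, the \emph{$d$-light initialization} of $G$ keeps the $d$ lightest edges at each node, or all of them if there are fewer~\cite{ABSKS20}. The first lemma is the main structural result of~\cite{ABSKS20}, with the bound on weights noted in~\cite{EGN21}. We recall the argument.

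\begin{lemma}[\cite{ABSKS20,EGN21}]\label{lem:nbhd}
Let $F$ be a set of edges of a shortest path, each of weight at most $\omega$ and none in the $d$-light initialization. Then at least $d|F|/6$ nodes are joined to an endpoint of an edge of $F$ by an initialization edge of weight at most $\omega$.
\end{lemma}
\begin{proof}
List the edges of $F$ along the path, with weights $w_1,w_2,\dots$ and first endpoints $u_1,u_2,\dots$. Call an index $k$ \emph{good} if $k=1$ or $w_k\le w_{k-1}$. Reversing the path if necessary, at least half of the indices are good. Let $N_i$ be the set of far ends of the $d$ lightest edges at $u_i$; these edges weigh at most $w_i$. If $N_i$ meets $N_k$, where $i<k$ and $k$ is good, then
\[
w_i+\dots+w_{k-1}\le\dist_G(u_i,u_k)\le w_i+w_k\le w_i+w_{k-1},
\]
so $k\le i+2$. Hence each node lies in $N_k$ for at most three good indices $k$. \qed
\end{proof}

The second ingredient is the main theorem of~\cite{JMW20}, specialized to candidates of unit cost. Its authors list shortest path preferences in a network among their examples.

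\begin{theorem}[{\cite[Theorem 1]{JMW20}}]\label{thm:jmw}
Suppose that each of $n$ voters ranks all subsets of a finite set $E$, with ties allowed, and never ranks a set strictly below one of its subsets. For every $K>0$ there is $A\subseteq E$ with $|A|\le K$ such that, for every nonempty $F\subseteq E$, at most $32n|F|/K$ voters strictly prefer $F$ to $A$.
\end{theorem}

Together they give the lemma behind all of our constructions.

\begin{lemma}\label{lem:stable}
Let $H_0\subseteq G$ contain the $d$-light initialization, and let $S\subseteq V$. One can add at most $400|S|n/d$ edges to $H_0$ so that the resulting subgraph $H$ has the following property. For all $r,r'\in S$ and every shortest $u\leadsto u'$ path $\pi$ in $G$ whose edges weigh at most $\omega$,
\[
\dist_H(r,r')\le\dist_{H_0}(r,u)+\dist_G(u,u')+\dist_{H_0}(u',r')+2\omega.
\]
\end{lemma}
\begin{proof}
For each $r\in S$, let each node $v$ rank the sets $A\subseteq E$ by $\dist_{H_0\cup A}(r,v)$, preferring smaller values. Let $A_r$ be given by Theorem~\ref{thm:jmw} with $K=400n/d$, and put $H=H_0\cup\bigcup_{r\in S}A_r$.

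Given $r,r',\pi$, let $F$ be the set of edges of $\pi$ outside $H_0$. If $F$ is empty, the claim is clear. Otherwise, at most $0.16\,d|F|<d|F|/6$ nodes prefer $F$ to $A_r$ in the election for $r$, or to $A_{r'}$ in the election for $r'$. By Lemma~\ref{lem:nbhd}, some node $v$ does neither and is joined in $H_0$ to a node $x\in\pi$ by an edge of weight at most $\omega$. Then
\[
\dist_H(r,v)\le\dist_{H_0\cup F}(r,v)\le\dist_{H_0}(r,u)+\dist_G(u,x)+\omega,
\]
and in the same way $\dist_H(r',v)\le\dist_{H_0}(r',u')+\dist_G(u',x)+\omega$. Add the two inequalities. \qed
\end{proof}

\section{Spanner Constructions}

\subsection{Subset Spanners}

\begin{proof}[of Theorem~\ref{thm:subset}]
Apply Lemma~\ref{lem:stable} to the $d$-light initialization, with $d=\lceil|S|^{1/2}\rceil$. The size is $O(nd+|S|n/d)=O(n|S|^{1/2})$. For $s,t\in S$, take $r=u=s$, $r'=u'=t$, and $\omega=W(s,t)$. \qed
\end{proof}

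\subsection{All-pairs and Pairwise Spanners}

Say that $(s,t)$ is \emph{anchored} by $H_0$ and $S$ if either $\pi(s,t)\subseteq H_0$, or there are nodes $u,u'$, in this order on $\pi(s,t)$, such that
\begin{itemize}
\item the subpaths $s\leadsto u$ and $u'\leadsto t$ lie in $H_0$, and
\item $u$ and $u'$ are joined to nodes $r,r'\in S$ by edges of $H_0$ of weight at most $W(s,t)$.
\end{itemize}
In the second case, Lemma~\ref{lem:stable} gives $\dist_H(r,r')\le\dist_G(u,u')+4W(s,t)$. So in both cases an anchored pair has error at most $6W(s,t)$ in $H$.

\begin{proof}[of Theorem~\ref{thm:six}]
For all pairs, let $d=\lceil n^{1/3}\rceil$ and put each node into $S$ independently with probability $1/d$. Start $H_0$ as the $d$-light initialization. As in~\cite{BS07}, each node then adds its edges in order of increasing weight, up to and including the first one that leads to $S$ (all of them, if none does). This costs at most $d$ edges per node in expectation. An endpoint of an edge $e\notin H_0$ now has an edge of $H_0$ to $S$ of weight at most $w(e)$. Hence every pair is anchored: take $u$ and $u'$ to be the outer endpoints of the first and last edges of $\pi(s,t)$ outside $H_0$. The expected size of $H$ is $O(nd+n^2/d^2)=O(n^{4/3})$.

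For $p$ demand pairs we may now assume $p\le n^{4/3}$. We follow the scheme of~\cite{ABSKS20,Bod22}. Let $d=\lceil p^{1/4}\rceil$ and $\ell=\lceil n/p^{3/4}\rceil$. Form $H_0$ from the $d$-light initialization by adding, for each demand pair, the first $\ell$ and last $\ell$ edges of $\pi(s,t)$ that the initialization lacks (all of them, if there are at most $2\ell$). Let $S$ be the union of two independent samples of nodes, each taken at rate $1/(d\ell)$.

By Lemma~\ref{lem:nbhd}, each pair is anchored with probability at least $(1-e^{-1/6})^2>1/50$. Also, $|S|>200n/(d\ell)$ with probability at most $1/100$. So some outcome has $|S|\le200n/(d\ell)$ and anchors at least $p/100$ pairs. Lemma~\ref{lem:stable} serves these pairs with
\[
O\big(nd+p\ell+n^2/(d^2\ell)\big)=O(np^{1/4})
\]
edges. Repeat on the remaining pairs and take the union. The sizes form a geometric series. \qed
\end{proof}

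\section{All-pairs Lower Bounds}

Write $[M]=\{0,\dots,M-1\}$, and let $|\cdot|$ and $|\cdot|_1$ denote the Euclidean and $\ell_1$ norms of vectors. We use Behrend's construction in the following form.

\begin{lemma}[\cite{Beh46}]\label{lem:behrend}
There is $U\subseteq[M]$ with $|U|\ge M/2^{O(\sqrt{\log M})}$ in which $u'+u''+u'''=3u$ holds only when $u'=u''=u'''=u$. In particular, $u'+u''=2u$ holds in $U$ only when $u'=u''=u$.
\end{lemma}
\begin{proof}
Let $M$ be large, $k=\lceil\sqrt{\log M}\rceil$, and $b=\lfloor M^{1/k}/3\rfloor$. Some sphere about the origin contains at least $b^k/(kb^2)$ points of $[b]^k$. Read these points as numbers in base $3b$. Sums of three involve no carries, and the Euclidean ball is strictly convex. \qed
\end{proof}

\subsection{Forcing Error at the Endpoints}

\begin{definition}\label{def:system}
Let $G_0$ have maximum edge weight $W$. Let $T$ be a set of pairwise nonadjacent nodes, called \emph{terminals}, all of whose incident edges weigh $W$. For $c\ge4$, a family $\Pi$ of simple paths between distinct terminals is a \emph{$(c,\ell,\Delta)$-system} if, for each $\pi\in\Pi$ with endpoints $s,t$:
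\begin{enumerate}
\item[(a)] every simple $s\leadsto t$ path of length at most $w(\pi)+cW$ has the same first and last edges as $\pi$;
\item[(b)] $\pi$ is the only simple $s\leadsto t$ path of length at most $w(\pi)+(c-4)W$;
\item[(c)] $\pi$ has $\ell$ \emph{private} edges, which touch no terminal and lie on no other path of $\Pi$;
\item[(d)] each end edge of $\pi$ is an end edge of at most $\Delta$ paths of $\Pi$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:twins}
Given a $(c,\ell,\Delta)$-system, let $G$ be obtained from $G_0$ by replacing each terminal with $\Delta\ell$ copies, which have the same neighbors and edge weights. Then every $+cW$ spanner of $G$ has at least $\ell|\Pi|/2$ edges.
\end{lemma}
\begin{proof}
Let $H$ be such a spanner, with $m$ edges. Call an edge of $G_0$ at a terminal \emph{full} if $H$ contains all $\Delta\ell$ of its copies. By (d), at most $\Delta\cdot m/(\Delta\ell)=m/\ell$ paths of $\Pi$ have a full end edge. We show that $H$ contains the private edges of every other path $\pi$. By (c) there are then at most $m/\ell$ other paths, and the lemma follows.

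Let $s,t$ be the endpoints of $\pi$. Choose copies $s^*,t^*$ of them at which $H$ lacks the first and last edge of $\pi$, respectively. Then $H$ has an $s^*\leadsto t^*$ path $Q$ of length at most $w(\pi)+cW$. Let $s'$ be the last copy of $s$ on $Q$, and let $t'$ be the first copy of $t$ after $s'$. Project $Q[s'\leadsto t']$ to $G_0$ and erase loops, obtaining a simple path $Q'$. The projected walk visits $s$ and $t$ only at its ends, so its first and last edges survive in $Q'$. By (a), they are the end edges of $\pi$. Therefore $s'\ne s^*$ and $t'\ne t^*$.

Distinct copies of a terminal are at distance at least $2W$. Hence $w(Q')\le w(\pi)+(c-4)W$, and $Q'=\pi$ by (b). So $Q$ contains the private edges of $\pi$. \qed
\end{proof}

Both graphs below are \emph{layered}: every edge joins two consecutive layers, and each path of $\Pi$ runs \emph{forward}, from the first layer to the last. Nodes are identified by their layer and their labels.

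\subsection{Unweighted Graphs}

\begin{proof}[of Theorem~\ref{thm:unweighted}]
Let $R$ be a large integer, $\ell=R^3$, and $r=R^7$. By Lemma~\ref{lem:behrend}, there are injections
\[
f\colon[r]^{10}\to[M],\qquad f'\colon[\ell r^2]\to[M'],\qquad M=R^{70+o(1)},\quad M'=R^{17+o(1)},
\]
whose images contain no nontrivial solution of $u'+u''=2u$. The family $\Pi$ has one path for each choice of
\[
h\in[M],\quad h'\in[M'],\quad\alpha,\beta\in[\ell r]^5,\quad v\in[r]^{10},\quad\gamma\in[\ell r^2].
\]
Put $x=(\alpha,\beta)\in\Z^{10}$, $g=h+2f(v)$, and $g'=h'+2f'(\gamma)$. The path visits, in order:
\begin{enumerate}
\item the left terminal $(h,h',\alpha)$, and then, through a \emph{tail} of three edges, the node $(h,h',\alpha,v)$;
\item for $i=0,\dots,\ell$, the node of the $i$th middle layer labeled
\[
\big(h+f(v),\ h'+f'(\gamma),\ x+iv,\ \gamma+2\ip{v}{x}+i|v|^2\big);
\]
\item the node $(g,g',\beta,v)$, and then, through a tail of three edges, the right terminal $(g,g',\beta)$.
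\end{enumerate}
Tails with the same ends are identical, and other tails are internally disjoint. Let $G_0$ be the union of these paths. We check that $\Pi$ is a $(5,\ell,R^{67})$-system. Fix $\pi$, with parameters as above.

(a) A simple path $Q$ with the same endpoints and at most five more edges has at most two backward steps. So it cannot traverse a tail backward, and it uses exactly one tail on each side, say with labels $v_1$ and $v_2$. Assign to the inner end of a left tail the value $h+f(v)$ computed from its own labels, to the inner end of a right tail the value $g-f(v)$, and to a middle node its first label. Edges outside the tails preserve this value. Thus $f(v_1)+f(v_2)=g-h=2f(v)$, and $v_1=v_2=v$.

(b) If $Q$ has at most one more edge than $\pi$, then it has no backward step. It enters the middle by an edge created for some $\gamma_1$ and $x_1=(\alpha,\cdot)$, and it leaves by an edge created for some $\gamma_2$ and $x_2=(\cdot,\beta)$. Middle edges preserve the second label, so $f'(\gamma_1)+f'(\gamma_2)=2f'(\gamma)$ and $\gamma_1=\gamma_2=\gamma$.

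For a middle node with last two labels $(y,\tau)$, consider $\tau-2\ip{v}{y}$. Along $Q$ this quantity starts at $\gamma$ and ends at $\gamma-\ell|v|^2$. A step by $(v',|v'|^2)$ changes it by $|v'-v|^2-|v|^2$. So all $\ell$ steps have $v'=v$. Hence $x_1=x_2=(\alpha,\beta)$, and $Q=\pi$.

(c) Each of the $\ell$ middle edges of $\pi$ determines $v$, then $x$ and $\gamma$, and then $h$ and $h'$.

(d) A tail determines all parameters except $\gamma$ and one of $\alpha,\beta$. This leaves $\ell r^2(\ell r)^5=R^{67}$ choices.

It remains to count. There are $O(MM'(\ell r)^5)=R^{137+o(1)}$ terminals. Each has at most $R^{70}$ tails, and receives $\Delta\ell=R^{70}$ copies in Lemma~\ref{lem:twins}. The middle has $O(\ell\cdot MM'\cdot(\ell r)^{10}\cdot\ell r^2)=R^{207+o(1)}$ nodes. So $G$ has at most $R^{207+o(1)}$ nodes, and every $+5$ spanner has at least
\[
\tfrac12\,\ell|\Pi|=\tfrac12\,\ell\cdot MM'\cdot(\ell r)^{10}\cdot r^{10}\cdot\ell r^2=R^{277+o(1)}
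\]
edges. Since $277/207=4/3+1/207$, the theorem follows by padding with isolated nodes. \qed
\end{proof}

\subsection{Weighted Graphs}

We now prove Theorem~\ref{thm:weighted}. Let $J$ be a large integer, and set
\[
B=2^J,\qquad R=B^J,\qquad\ell=R^2,\qquad W=1/20.
\]
Note that $J=\sqrt{\log_2R}$. Let $U\subseteq[R/4]$ be given by Lemma~\ref{lem:behrend}, so that $|U|\ge R/2^{O(J)}$.

Let $\Theta$ consist of the numbers in $[R]$ whose $J$ digits in base $B$ are all less than $B/4$. Then $|\Theta|=R/4^J$. For $\vartheta\in\Theta$ and $1\le j\le J$, let $\vartheta^{(j)}=\lfloor\vartheta B^j/R\rfloor$ be the number formed by the leading $j$ digits, and let $\dig_j(\vartheta)=\vartheta^{(j)}\bmod B$ be the $j$th digit. The restriction on digits gives
\begin{equation}\label{eq:frac}
0\le\vartheta B^j/R-\vartheta^{(j)}<1/4.
\end{equation}
A \emph{direction} is a vector $\theta=(\theta_1,\theta_2)\in\Theta^2$.

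We first describe an infinite layered host graph; $G_0$ will be a finite part of it. A \emph{step} is the set of edges between two consecutive layers. Each step consists of just one of the following two kinds of edges.
\begin{itemize}
\item A \emph{link} has a length $L\ge1$. It stands for a path of $\lceil L/W\rceil$ edges of equal weight, through new nodes.
\item A \emph{short edge} has \emph{nominal} length $W/2$ and a \emph{perturbation} $\gamma$. Its true weight is $W/2+\eps\gamma$, for a small $\eps>0$ chosen below.
\end{itemize}
The nominal length of a link is its true length.

\subsubsection{The middle.}
Every middle layer has node set $\{(x,y):x\in\Z^2,\ y\in\Z\}$. The steps are grouped into rounds $i=0,\dots,\ell-1$.

Round $i$ begins with a \emph{dense step}. For all $x,y,y'$, it joins $(x,y)$ to $(x,y')$ by a short edge of perturbation $(y'-y)^2/2$.

The round continues with one \emph{switch} of type $(m,j)$ for each $m\in\{1,2\}$ and each $1\le j\le J$ such that $B^j$ divides $i$, in any fixed order. This switch has \emph{index} $k=(i/B^j)\bmod B^j$. It joins $(x,y)$ to $(x,y)$ by a \emph{straight} link of length $B^j$, and to
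\[
\Big(x+B^je_m,\ \ y-B^{m-1}\ell^2\big(((k+1)\bmod B)-(k\bmod B)\big)\Big)
\]
by a \emph{turning} link of length $B^j+k+\frac12$. Here $e_1,e_2$ are the unit vectors.

A forward path is \emph{steered by $\theta$} if, at every switch of type $(m,j)$ and index $k$, it turns exactly when $k<\theta_m^{(j)}$. Define $X(\theta)\in\Z^2$ and $S(\theta)\in\Z$ by
\[
X(\theta)_m=\sum_{j=1}^J\frac{\ell}{B^j}\,\theta_m^{(j)},\qquad
S(\theta)=\ell\sum_{j=1}^JB^{2(J-j)}\big(\dig_j(\theta_1)+B\dig_j(\theta_2)\big).
\]
The coordinates of $X(\theta)$ are multiples of $R$ in $[0,J\ell]$. The number $S(\theta)/\ell\in[\ell]$ interleaves the digits of $\theta_1$ and $\theta_2$, so it determines $\theta$.

\begin{lemma}\label{lem:drift}
On a path steered by $\theta$, the switches change $x$ by $X(\theta)$ and $y$ by $-\ell S(\theta)$ in total. At any point of round $i$, the switches so far have changed $y$ by $-iS(\theta)\pm O(JB^2\ell^2)$.
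\end{lemma}
\begin{proof}
The indices of the switches of type $(m,j)$ run through $[B^j]$ in increasing order, once every $B^{2j}$ rounds. In each of these $\ell/B^{2j}$ runs, the path turns at the first $\theta_m^{(j)}$ switches. The first $k$ turns of a run change $y$ by $-B^{m-1}\ell^2(k\bmod B)$, because the changes telescope. So a complete run changes $x$ by $B^j\theta_m^{(j)}e_m$ and $y$ by $-B^{m-1}\ell^2\dig_j(\theta_m)$. Summing gives the totals.

At any point of round $i$, the change in $y$ due to type $(m,j)$ is within $B^2\ell^2$ of $-(i/B^{2j})B^{m-1}\ell^2\dig_j(\theta_m)$. Over the $2J$ types, these values sum to $-iS(\theta)$. \qed
\end{proof}

\subsubsection{The two ends.}
Before the middle come four layers, called $T,C,D,F$, and after it come four layers, called $F',D',C',T'$. The terminals lie in $T$ and $T'$. The labels range over $\iota,\kappa,h\in\Z^2$; $\alpha,\beta\in\Z$; $a,b,z\in[R]^2$; $\theta\in\Theta^2$; and $u\in U^2$. The links are as follows.
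\begin{center}
\small
\setlength{\tabcolsep}{4pt}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|l|}
\hline
Name & From & To & Condition & Length\\ \hline
tail & $T(\iota,h,\alpha)$ & $C(\iota,\theta,a,\alpha)$ & $a=h+u$ & $1$\\
delay & $C(\iota,\theta,a,\alpha)$ & $D(\iota,\theta,a,\alpha)$ & & $4\ell+2|\theta|^2$\\
feeder & $D(\iota,\theta,a,\alpha)$ & $F(\iota,\theta,a,\alpha,z)$ & $z-a\in U\times\{0\}$ & $6R+\ip{\theta}{z}/R$\\ \hline
feeder & $F'(\kappa,\theta,b,\beta,z)$ & $D'(\kappa,\theta,b,\beta)$ & $b-z\in\{0\}\times U$ & $6R-\ip{\theta}{z}/R$\\
delay & $D'(\kappa,\theta,b,\beta)$ & $C'(\kappa,\theta,b,\beta)$ & & $4\ell+2|\theta|^2$\\
tail & $C'(\kappa,\theta,b,\beta)$ & $T'(\kappa,b+u,\beta)$ & & $1$\\ \hline
\end{tabular}
\end{center}
The ends are attached to the middle by short edges, for all $\lambda,\eta\in[\ell]$:
\begin{itemize}
\item If $\lfloor\eta/R\rfloor=a_1$, an \emph{entry edge} joins $F(\iota,\theta,a,\alpha,z)$ to the node $(\iota+4R\theta+z,\,y)$ of the first middle layer, where $y=\ell(\alpha+4\lambda)+\eta$. Its perturbation is $S(\theta)y+2\ell\lambda^2+\lambda\eta$.
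\item If $\eta\bmod R=b_2$, an \emph{exit edge} joins the node $(\kappa-4R\theta+z,\,y)$ of the last middle layer to $F'(\kappa,\theta,b,\beta,z)$, where $y=\ell(\beta-4\lambda)+\eta$. Its perturbation is $-S(\theta)y+2\ell\lambda^2-\lambda\eta$.
\end{itemize}

\subsubsection{The paths.}
The family $\Pi$ has one path for each choice of
\[
\iota\in\{0,R,\dots,(R-1)R\}^2,\quad\theta\in\Theta^2,\quad h\in[R/4]^2,\quad u\in U^2,\quad\alpha,\lambda\in[\ell].
\]
Given these, put
\begin{gather*}
a=h+u,\qquad z=a+(u_1,0),\qquad b=h+2u,\qquad\eta=Ra_1+b_2,\\
\kappa=\iota+8R\theta+X(\theta),\qquad\beta=\alpha+9\lambda.
\end{gather*}
The path starts at $T(\iota,h,\alpha)$, follows links to $F(\iota,\theta,a,\alpha,z)$, and takes the entry edge for $(\lambda,\eta)$. In the middle it is steered by $\theta$, and it adds $S(\theta)+\lambda$ to $y$ in every dense step. By Lemma~\ref{lem:drift}, it arrives at
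\[
x=\kappa-4R\theta+z,\qquad y=\ell(\alpha+5\lambda)+\eta=\ell(\beta-4\lambda)+\eta.
\]
It takes the exit edge to $F'(\kappa,\theta,b,\beta,z)$, and follows links to $T'(\kappa,h+3u,\beta)$.

Let $G_0$ be the union of these paths. Choose $\eps>0$ so that $\eps\sum|\gamma|<W/4$, where the sum is over all short edges of $G_0$. Then the true and nominal lengths of any simple path differ by less than $W/4$. All weights lie in $(0,W]$, and the edges of the tails weigh exactly $W$.

The next lemma shows that the links must be chosen correctly even when an error of $4W$ is allowed.

\begin{lemma}\label{lem:coarse}
Let $\pi\in\Pi$ have direction $\theta$, and let $Q$ be a simple path with the same endpoints and $w(Q)\le w(\pi)+4W$. Then $Q$ traverses no link backward, uses the same tails, delays, and feeders as $\pi$, and turns at the same switches. If $w(Q)\le w(\pi)$, then $Q$ traverses no short edge backward either.
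\end{lemma}
\begin{proof}
A simple path between terminals traverses any link that it enters completely, so we treat links as single edges. Give each node a \emph{position} $\xi\in\Z^2$. For a node whose own labels are $\iota$ or $\kappa$, $\theta'$, and $z$, it is defined by
\[
\begin{array}{c|c|c|c|c|c|c}
T,C&D&F&\text{middle}&F'&D'&C',T'\\ \hline
\iota&\ \iota+4R\theta'\ &\ \iota+4R\theta'+z\ &x&\ \kappa-4R\theta'+z\ &\ \kappa-4R\theta'\ &\kappa
\end{array}
\]
Short edges preserve $\xi$. Write $\delta=\theta'-\theta$. Define the potential $\varphi=\ip{\theta}{\xi}/R$, except that we add $|\delta|_1$ in layer $D$ and subtract $|\delta|_1$ in layer $D'$. For a forward edge $e=(v,v')$ of nominal length $\len(e)$, the \emph{reduced length} $\len(e)-\varphi(v')+\varphi(v)$ is
\[
\begin{array}{ll}
1&\text{for a tail,}\\
4\ell-2|\theta|^2+\big(2|\delta|^2-|\delta|_1\big)&\text{for a delay on either side,}\\
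6R+\big(|\delta|_1\pm\ip{\delta}{z}/R\big)&\text{for a feeder ($+$ on the left, $-$ on the right),}\\
W/2&\text{for a short edge,}\\
B^j&\text{for a straight link,}\\
B^j+\big(k+\tfrac12-\theta_mB^j/R\big)\quad&\text{for a turning link.}
\end{array}
\]
Let $\slack(e)$ be the reduced length of $e$ minus that of the edge of $\pi$ in the same step. Then:
\begin{itemize}
\item tails and short edges have slack $0$;
\item a delay has slack $0$ if $\theta'=\theta$, and slack in $[1,4\ell]$ otherwise;
\item a feeder has slack in $[0,4R]$, since $z\in[R]^2$;
\item a link at a switch has slack $0$ if it is of the same kind as that of $\pi$, and otherwise has slack $|k+\frac12-\theta_mB^j/R|\in[\frac14,B^j]$, by~\eqref{eq:frac}.
\end{itemize}
In every case $0\le\slack(e)\le\len(e)$.

To the potential of each node, add the reduced lengths of the edges of $\pi$ before its layer. The new potential increases by $\len(e)-\slack(e)$ along each forward edge $e$. Summing along $Q$ and along $\pi$ gives
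\begin{equation}\label{eq:slack}
\len(Q)-\len(\pi)=\sum_{e\in Q\text{ forward}}\slack(e)+\sum_{e\in Q\text{ backward}}\big(2\len(e)-\slack(e)\big).
\end{equation}
All terms are nonnegative, and the left side is less than $4W+W/2<1/4$. A backward link would contribute at least $1$, so $Q$ crosses each step of links exactly once, forward. Moreover, both of its delays have direction $\theta$, and it turns at the same switches as $\pi$.

Let $z'$ and $z''$ be the last labels of the two feeders of $Q$. Between these feeders, the position changes from $\iota+4R\theta+z'$ to $\kappa-4R\theta+z''$. Only the switches change it, and they do so by $X(\theta)$. Hence $z'=z''$. Now follow the labels of $Q$ from $h$ to $h+3u$. In each coordinate, the two tails and one of the feeders each add an element of $U$. By Lemma~\ref{lem:behrend}, all three elements equal the corresponding coordinate of $u$. So $Q$ has the same tails, delays, and feeders as $\pi$.

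Finally, if $w(Q)\le w(\pi)$, then the left side of~\eqref{eq:slack} is less than $W/2$, while a backward short edge would contribute $W$. \qed
\end{proof}

The perturbations then decide among the short edges.

\begin{lemma}\label{lem:fine}
Every $\pi\in\Pi$ is the unique shortest path between its endpoints.
\end{lemma}
\begin{proof}
Let $Q$ be a simple path with the same endpoints and $w(Q)\le w(\pi)$. By Lemma~\ref{lem:coarse}, $Q$ runs forward, uses the same nodes of $F$ and $F'$ as $\pi$, and has the same nominal length. It remains to compare perturbations. Write $S=S(\theta)$. Suppose that $Q$ enters the middle at $y_0=\ell(\alpha+4\lambda')+\eta'$, leaves it at $y_1=\ell(\beta-4\lambda'')+\eta''$, and adds $S+\lambda+\rho_i$ to $y$ in the dense step of round $i$.

By Lemma~\ref{lem:drift}, $\sum_i\rho_i=y_1-y_0-\ell\lambda$. So, up to a constant depending only on $\pi$, the dense steps of $Q$ have total perturbation $\frac12\sum_i\rho_i^2+(S+\lambda)(y_1-y_0)$. When we add the entry and exit edges, the terms $Sy_0$ and $Sy_1$ cancel. Again up to a constant, the total is
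\[
\frac12\sum_i\rho_i^2+\Big(2\ell(\lambda'-\lambda)^2+(\lambda'-\lambda)\eta'\Big)+\Big(2\ell(\lambda''-\lambda)^2-(\lambda''-\lambda)\eta''\Big).
\]
Since $\eta',\eta''\in[\ell]$, the two bracketed terms are nonnegative, and they vanish only for $\lambda'=\lambda$ and $\lambda''=\lambda$, respectively. The whole expression is $0$ for $\pi$. Therefore $Q$ has $\lambda'=\lambda''=\lambda$ and $\rho_i=0$ for all $i$.

It follows that $y_1=y_0+\ell\lambda$, and so $\eta'=\eta''$. The entry edge requires $\lfloor\eta'/R\rfloor=a_1$, and the exit edge requires $\eta''\bmod R=b_2$. Thus $\eta'=\eta$, and $Q=\pi$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:weighted}]
We claim that $\Pi$ is a $(4,\ell,\ell)$-system. Conditions (a) and (b) follow from Lemmas~\ref{lem:coarse} and~\ref{lem:fine}.

For (c), consider any of the $\ell$ edges of $\pi$ in dense steps. It determines $S(\theta)+\lambda$, and hence $\theta$ and $\lambda$. Knowing these, we can trace the path back to its node $(\iota+4R\theta+z,\ \ell(\alpha+4\lambda)+\eta)$ in the first middle layer. Reducing the two labels modulo $R$ and $\ell$ gives $z$ and $\eta$, and then $\iota$ and $\alpha$. Next, $\eta$ gives $a_1$ and $b_2$, while $a_2=z_2$ and $b_1=z_1$. Finally $u=b-a$ and $h=a-u$. So the edge is private.

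For (d), a tail and the value of $\lambda\in[\ell]$ together determine all the parameters.

Now we count the nodes of the graph $G$ of Lemma~\ref{lem:twins}. On the paths of $\Pi$, the labels $\iota,\kappa$ take $O(J^2R^2)$ values, since their coordinates are multiples of $R$ in $[0,(J+9)R^2]$. Each of $\theta,h,h+3u,a,b,\alpha,\beta$ takes $O(R^2)$ values. A link of length $L$ contributes $O(L)$ nodes.
\begin{itemize}
\item There are $O(J^2R^6)$ terminals, each with $\ell^2=R^4$ copies.
\item There are $O(J^2R^{10})$ tails of length $1$, $O(J^2R^8)$ delays of length $O(R^2)$, and $O(J^2R^9)$ feeders of length $O(R)$.
\item In the middle, the coordinates of $x$ are $O(J\ell)$. In round $i$, the dense steps so far have added $iS(\theta)+O(\ell^2)$ to $y$, so Lemma~\ref{lem:drift} gives $|y|=O(JB^2\ell^2)$. Hence each middle layer has $O(J^3B^2R^8)$ nodes. There are $\ell$ dense steps. Each of the $2J$ types $(m,j)$ has $\ell/B^j$ switches, with two links of length at most $2B^j$ per node. In all, the middle has $O(J^4B^2R^{10})$ nodes.
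\end{itemize}
So $G$ has at most $R^{10}2^{O(J)}$ nodes. By Lemma~\ref{lem:twins}, every $+4W$ spanner of $G$ has at least
\[
\tfrac12\,\ell|\Pi|=\tfrac12\,\ell\cdot R^2\cdot|\Theta|^2\cdot(R/4)^2\cdot|U|^2\cdot\ell^2\ge R^{14}/2^{O(J)}
\]
edges. Given $n$, take the largest $J$ for which the bound on the number of nodes is at most $n$, and pad with isolated nodes. Increasing $J$ by one multiplies $R=2^{J^2}$ by $2^{2J+1}$, so $R^{10}\ge n/2^{O(J)}$. Since $J=O(\sqrt{\log n})$, the theorem follows. \qed
\end{proof}

\section{Conclusions and Open Problems}

For weighted graphs, the optimal exponents at errors $+2W$, $+4W$, and $+6W$ are $3/2$, $7/5$, and $4/3$, and $6W$ is the least error at which the exponent $4/3$ is attained.

The main question left open is the exponent for $+4$ spanners of unweighted graphs, and for $+cW$ spanners with $4<c<6$. Both lie between $4/3+1/207$ and $7/5$. The proof of Theorem~\ref{thm:weighted} does not extend to these cases, because its dense steps rely on very small differences in weight. It does show that an improvement to the exponent of Chechik's spanner must use an argument that fails for weighted graphs.

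Finally, Lemma~\ref{lem:stable} is an existence statement, and we make no claim about running time. It would be interesting to construct the spanners of Theorems~\ref{thm:six} and~\ref{thm:subset} in polynomial time.

\end{document}
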